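# Crystals from Stokes data for every simple Lie algebra and every real regular irregular type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Xu showed that the WKB limit of the connection matrix of the quantum confluent hypergeometric equation is Schensted deletion. His theorem concerns $\mathfrak{gl}_n$, the vector representation, and one degenerate value of the irregular type. We determine the limit for every simple Lie algebra, every pair of irreducible modules and every real regular irregular type. Up to phases it is the decomposition isomorphism for the tensor product of crystals, with a power-saving error that is uniform on the whole Weyl chamber. In the same generality we prove that the Stokes matrices give the Kashiwara operators. At non-degenerate points this was known only for $\mathfrak{gl}_n$ and under an unproved hypothesis, which we show can fail.

## 1. Introduction

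### 1.1 The equation and previous results

Let $\mathfrak g$ be a complex simple Lie algebra, $\mathfrak h$ the real span of the coroots, and $\mathfrak h_+$ the open dominant chamber. An invariant form, positive on $\mathfrak h$, identifies $\mathfrak h$ with $\mathfrak h^*$. Choose real root vectors with $(e_\alpha,e_{-\alpha})=1$, exchanged by the Cartan anti-involution. Modules are finite-dimensional, with their real structures and inner products, so that $e_\alpha^*=e_{-\alpha}$. Write $V_\lambda$ for an irreducible module and $B(\lambda)$ for its crystal. The Casimir tensor is $\Omega=\Omega_0+\sum_\alpha e_\alpha\otimes e_{-\alpha}$, with $\Omega_0\in\mathfrak h\otimes\mathfrak h$.

For irreducible $V,W$, $\chi\in\mathfrak h_+$ and $h>0$, consider on $V\otimes W$ the equation

$$\frac{dF}{dz}=\kappa\Big(\chi^{(2)}+\frac{\Omega}{z}\Big)F,\qquad \kappa=\frac{h}{2\pi\mathrm i}.\tag{1}$$

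Other chambers reduce to $\mathfrak h_+$ by the Weyl group. Let $F_0\sim z^{\kappa\Omega}$ be the canonical solution at $0$. Let $F_\pm\sim e^{\kappa z\chi^{(2)}}z^{\kappa\Omega_0}$ be the canonical solutions at $\infty$, for $\arg z\in(-\pi,\pi)$ and $(-2\pi,0)$ respectively. The connection matrix and the Stokes matrix are defined by

$$F_0=F_+C(\chi),\qquad F_+=F_-S(\chi).$$

For $\mathfrak{sl}_n$, $W=\mathbb C^n$ and $\chi=-2\pi u$, this is the equation of [X1]. Passing to $\mathfrak{gl}_n$ changes neither $C$ nor $S$.

The best previous results known to me are the following.

* For $\mathfrak{gl}_n$ and $W=\mathbb C^n$, Xu first takes a regularized limit $u\to u_{\rm cat}$ to a caterpillar point, where closed formulas exist, and then lets $h\to\infty$. The connection matrix gives Schensted deletion [X1]. The Stokes matrices give the Kashiwara operators on generic Gelfand–Tsetlin vectors [X2].
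* For other real $u$, Xu obtains the statement on Stokes matrices, for generic vectors, *assuming* that their matrix coefficients in the Bethe basis have the form $e^{hc}(1+O(h^{-1}))$ with $c\in\mathbb C$. See [X2] and [X3, Assumption 1].
* Halacheva, Kamnitzer, Rybnikov and Weekes [HKRW] construct crystals and their tensor products from eigenlines of Gaudin algebras. Brochier, Gordon and White [BGW] obtain RSK in this way. These results do not involve (1).
* Bethe vectors occur as leading terms of asymptotic solutions of the KZ equations [RV]. Varchenko [V] related these solutions to crystal bases for $\mathfrak{sl}_2$.

### 1.2 Facts used about Bethe vectors

Let $X_N=\{x=(z_1<\dots<z_N;\chi): z_j\in\mathbb R,\ \chi\in\mathfrak h_+\}$, a convex set. Put $K_\alpha=\frac12(e_\alpha e_{-\alpha}+e_{-\alpha}e_\alpha)$ and

$$\Gamma=\sum_{\alpha>0}K_\alpha\,d\log\alpha(\chi),\qquad A=d\Big(\sum_j z_j\chi^{(j)}\Big)+\sum_{j<k}\Omega^{(jk)}d\log(z_k-z_j)+\Delta(\Gamma),$$

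where $\Delta$ is the diagonal action on $N$ factors. The form $A$ defines the KZ and dynamical equations of [FMTV].

The Gaudin algebra $\mathcal A(x)\subset U(\mathfrak g)^{\otimes N}$ is generated by the images of the Feigin–Frenkel centre under the homomorphisms

$$g[-m]\longmapsto\sum_j (w-z_j)^{-m}g^{(j)}+\delta_{m1}(\chi,g)\qquad(g\in\mathfrak g,\ m\ge1),\tag{2}$$

for all $w\notin\{z_j\}$. We use four known facts.

**(G1)** $\mathcal A(x)$ is commutative and contains $\Delta(\mathfrak h)$ and the coefficients of $A$ ([R, FFT]; see [IKR, §1.1]).

**(G2)** On a tensor product of irreducible modules, $\mathcal A(x)$ has simple spectrum [FFR, HKRW, IKR] and is generated by real symmetric operators [L].

Hence there is a real orthonormal eigenbasis $\xi_b(x)$, analytic on $X_N$. These are the *Bethe vectors*. They are algebraic functions of $x$, and therefore semialgebraic [BCR, Ch. 8].

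**(G3)** [HKRW] For $N=1$ the Bethe vectors of $V_\lambda$ depend only on $\chi$. They are labelled by $B(\lambda)$, compatibly with weights, in such a way that their limits $\bar\xi_b$ at an interior point of the wall $\alpha_i=0$ satisfy

$$\mathbb C\,e_{\alpha_i}\bar\xi_b=\mathbb C\,\bar\xi_{\tilde e_ib},\qquad \mathbb C\,e_{-\alpha_i}\bar\xi_b=\mathbb C\,\bar\xi_{\tilde f_ib}.$$

A vector labelled by $0$ is zero.

**(G4)** [HKRW] Let $N=2$ and $z=z_2-z_1$. As $z\to\infty$, the Bethe vectors of $V_\lambda\otimes V_\mu$ tend, up to sign, to the vectors $\xi_a(\chi)\otimes\xi_b(\chi)$. As $z\to0$ they tend, up to sign, to the Bethe vectors of the summands in a fixed decomposition $V_\lambda\otimes V_\mu=\bigoplus V_\nu$. The resulting bijection $B(\lambda)\otimes B(\mu)\to\bigsqcup B(\nu)$ is an isomorphism of crystals.

We write $\xi_{a\otimes b}(\chi)$ for the limit at $0$ of the Bethe vector whose limit at $\infty$ is $\xi_a(\chi)\otimes\xi_b(\chi)$.

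The tensor product convention can be read off from $\mathbb C^2\otimes\mathbb C^2$. On the zero weight space the two eigenvalues of $\chi^{(2)}+\Omega/z$ do not cross. The larger one joins the symmetric vector at $z=0$ to $v_2\otimes v_1$ at $z=\infty$. So $\tilde f(1\otimes1)=2\otimes1$, which is Kashiwara's convention.

### 1.3 New results

Below, $h\ge1$. The exponent $\delta>0$ and the constant in $O(h^{-\delta})$ depend only on $\mathfrak g$, its form and the modules. In particular, **they do not depend on $\chi$**.

**Theorem A (connection matrices).** *Let $V=V_\lambda$ and $W=V_\mu$. For all $\chi\in\mathfrak h_+$, $a\in B(\lambda)$ and $b\in B(\mu)$,*

$$C(\chi)\,\xi_{a\otimes b}(\chi)=e^{\kappa\theta_{ab}(\chi)}\,\xi_a(\chi)\otimes\xi_b(\chi)+O(h^{-\delta}).$$

*The number $\theta_{ab}(\chi)$ is real, independent of $h$, and given by (6).*

For $\mathfrak{gl}_n$ this gives Schensted deletion, RSK and the inverse of the product of arbitrary tableaux (§4).

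Now fix a simple root $\alpha_i$ and put $q_i=e^{h(\alpha_i,\alpha_i)/4}$. Let $\nu$ be an extremal weight of $W$ with $\langle\nu,\alpha_i^\vee\rangle=1$. Let $w_+,w_-$ be unit vectors of weights $\nu,\nu-\alpha_i$, and let $S_i(\chi)\in\operatorname{End}V$ be the $(w_+,w_-)$ entry of $S(\chi)$. One can always take $W=V_{\varpi_i}$. For $W=\mathbb C^n$, $S_i$ is Xu's entry $(S_+)_{i,i+1}$.

**Theorem B (Stokes matrices).** *For every $i,\chi,h$ there is an orthonormal weight basis $(\eta_b)_{b\in B(\lambda)}$ of $V=V_\lambda$ such that $\eta_b=\xi_b(\chi)+O(h^{-\delta})$ and, exactly,*

$$S_i(\chi)\eta_b=s_b\,\eta_{\tilde f_ib},\qquad |s_b|^2=\big(q_i^{2\varphi_i(b)}-1\big)\big(1-q_i^{-2\varepsilon_i(b)-2}\big).$$

*In particular, the partial isometry in the polar decomposition of $S_i(\chi)$ sends each $\xi_b(\chi)$ to a unimodular multiple of $\xi_{\tilde f_ib}(\chi)$, up to $O(h^{-\delta})$. Its adjoint gives $\tilde e_i$ in the same way.*

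There is no genericity condition on $b$ or $\chi$. In §6 we show that the small correction from $\xi_b$ to $\eta_b$ cannot be omitted, and that the hypothesis quoted in §1.1 fails already for $\mathfrak{sl}_3$.

Both theorems rest on an adiabatic theorem. The connection $d-\kappa A$ is flat, since $dA=0$ and the coefficients of $A$ commute. It is unitary, since $\kappa$ is imaginary. Let $U(y,x)$ be its parallel transport from $x$ to $y$.

Write $A\xi_b=\ell_b\xi_b$ and $\omega_{ab}=\langle\xi_a,d\xi_b\rangle$, so that $\omega_{bb}=0$. Differentiating the eigenvalue equation and pairing with $\xi_a$ gives

$$d\ell_b=0,\qquad(\ell_a-\ell_b)\wedge\omega_{ab}=0.\tag{3}$$

Thus $\ell_b=d\sigma_b$ for a real function $\sigma_b$.

**Theorem C (uniform adiabatic theorem).** *On any tensor product of $N$ irreducible modules, uniformly in $x,y\in X_N$,*

$$U(y,x)\,\xi_b(x)=e^{\kappa(\sigma_b(y)-\sigma_b(x))}\,\xi_b(y)+O(h^{-\delta}).$$

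The usual adiabatic theorem [K1] does not give this, for two reasons. First, $A$ contains only the quadratic Gaudin Hamiltonians, so distinct Bethe vectors can have $\ell_a\equiv\ell_b$. This happens in rank at least two on the zero weight space of $\mathfrak g\otimes\mathfrak g$, where the flip composed with the Chevalley involution commutes with $A$. Second, $X_N$ is not compact and eigenvalues may cross. We treat these problems in §2 and §3. We do not compute $\delta$ or the arguments of the $s_b$.

## 2. Degenerate Bethe vectors do not mix

**Proposition 1.** *If $\ell_a\equiv\ell_b$ on $X_N$, then $\omega_{ab}\equiv0$.*

We realize the given system as a limit of one in which the relevant eigenvalues are distinct.

Let $\mathbb V$ be a tensor product of $M$ modules, each adjoint or minuscule. Add a zeroth factor $V_\Lambda$, with unit highest vector $v_\Lambda$, at a point $z_0<z_1$. Hats refer to this system on $V_\Lambda\otimes\mathbb V$. The coefficient of $dz_j$ in $\hat A$ is

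$$H_j=\chi^{(j)}+\sum_{k\ne j}\frac{\Omega^{(jk)}}{z_j-z_k}.$$

We have $\|H_0-\chi^{(0)}\|\le L/(z_1-z_0)$ for a constant $L$. Put $m(\chi)=\min_i\alpha_i(\chi)$. On the convex region $(z_1-z_0)m(\chi)>3L$, exactly $\dim\mathbb V$ eigenvalues of $H_0$ exceed $\Lambda(\chi)-m(\chi)/2$, and none equals it. Call the corresponding Bethe vectors *top*. Their span tends to $v_\Lambda\otimes\mathbb V$ as $z_1-z_0\to\infty$ with $\chi$ fixed.

**Lemma 2.** *For a suitable $\Lambda$, distinct top vectors have distinct eigenvalue forms $\hat\ell$.*

*Proof.* Fix $\chi\in\mathfrak h_+$ that is injective on the weight lattice. For $v\in\mathfrak h$, the operators $\Gamma(v)=\sum_{\alpha>0}\frac{\alpha(v)}{\alpha(\chi)}K_\alpha$ commute and are symmetric. On the zero weight space of the adjoint module, $K_\alpha y=\alpha(y)\alpha$. Hence

$$\Gamma(v)\chi=\sum_{\alpha>0}\alpha(v)\alpha,$$

which is a fixed positive multiple of $v$. So $\chi$ is a cyclic vector, and the eigenvalues $\beta_1(v),\dots,\beta_r(v)$ of $\Gamma(v)$ on that space are distinct linear forms. Choose a dominant weight $\Lambda\neq0$ at which they take distinct values.

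At the point $(Rz;\chi)$, with $R$ large, consider

$$\sum_jc_jH_j=D+\frac1R\sum_{j<k}\frac{c_j-c_k}{z_j-z_k}\,\Omega^{(jk)},\qquad D=\sum_jc_j\chi^{(j)}.\tag{4}$$

For generic real $c$, each eigenspace of $D$ is a tensor product of weight spaces, of weights $\mu_0,\dots,\mu_M$ say. We apply degenerate perturbation theory [K2, Ch. II] to such a block.

The first-order term involves only $\Omega_0$ and is a scalar. So the coefficients of $R^{-2}$ in the eigenvalues are the eigenvalues of the second-order operator. A step that changes $(\mu_j,\mu_k)$ by $(\alpha,-\alpha)$ can be undone only by the opposite step on the same pair. The second-order operator is therefore

$$-\sum_{j<k}\frac{c_j-c_k}{(z_j-z_k)^2}\sum_{\alpha}\frac{(e_{-\alpha}e_\alpha)^{(j)}(e_\alpha e_{-\alpha})^{(k)}}{\alpha(\chi)}=\sum_j\Gamma(v_j)^{(j)},\qquad v_j=\sum_{k\ne j}\frac{c_k-c_j}{(z_j-z_k)^2}\,\mu_k .$$

For the equality, substitute $e_\alpha e_{-\alpha}=K_\alpha+\alpha/2$ and combine $\alpha$ with $-\alpha$.

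Suppose $\mu_0=\Lambda$. All factors of the block are one-dimensional except the adjoint factors with $\mu_j=0$. Let $J$ index these. The difference of two eigenvalues of the second-order operator is $\sum_{j\in J}(\beta_{m_j}-\beta_{m'_j})(v_j)$, for two different tuples $m,m'$. Its coefficient of $c_0$ is

$$\sum_{j\in J}\frac{(\beta_{m_j}-\beta_{m'_j})(\Lambda)}{(z_j-z_0)^2}\not\equiv0 .$$

So, for generic $(c,z)$ and large $R$, every eigenvalue of (4) that comes from a block with $\mu_0=\Lambda$ is simple. These are the eigenvalues on the top vectors. ∎

*Proof of Proposition 1.* Let $V=V_1\otimes\dots\otimes V_N$ be the given product. The sum of the adjoint module and all minuscule modules is a faithful self-dual representation of the simply connected group. So each $V_j$ embeds, isometrically and over $\mathbb R$, in a tensor product $\mathbb V_j$ of $n_j\geq1$ such modules. Put $\mathbb V=\bigotimes\mathbb V_j$. The orthogonal projection $\pi:\mathbb V\to V$ commutes with $U(\mathfrak g)^{\otimes N}$. Choose $\Lambda$ by Lemma 2.

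**Step 1: the limit.** Place $V_\Lambda$ at $-1/\epsilon$. Place the factors of $\mathbb V_j$ at $z_j+\epsilon y_{jk}$, where $0=y_{j1}<\dots<y_{jn_j}$. For small $\epsilon>0$, $(x,y,\epsilon)$ are local coordinates on the parameter space of the large system.

The top vectors $\hat\xi_p$ are bounded algebraic functions. Near a generic point of the hypersurface $\epsilon=0$ they ramify only along that hypersurface. So there are an integer $e\geq1$ and a connected open set $\mathcal O$ of pairs $(x,y)$ on which they are analytic in $(x,y,s)$, with $\epsilon=s^e$, up to and including $s=0$.

At $s=0$ we have $\hat\xi_p=v_\Lambda\otimes\zeta_p(x,y)$, where the $\zeta_p$ form a real orthonormal basis of $\mathbb V$. The homomorphisms (2) of the large system converge to those defining $1\otimes\mathcal A(x)$. Hence the $\zeta_p$ are joint eigenvectors of $\mathcal A(x)$. Write $A\zeta_p=\ell^0_p\zeta_p$. Shrink $\mathcal O$ so that each difference $\ell^0_p-\ell^0_{p'}$ vanishes either identically or nowhere.

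**Step 2: if $\ell^0_p\equiv\ell^0_{p'}$, then $\langle\zeta_{p'},\partial\zeta_p\rangle=0$ for each coordinate vector field $\partial$ of $x$.** This is clear for $p=p'$, so let $p\neq p'$.

The operator $\hat A(\partial)+\epsilon^{-1}(\partial\chi)^{(0)}$ is analytic at $\epsilon=0$. There its compression to $v_\Lambda\otimes\mathbb V$ is $A(\partial)$ plus a scalar. Pair the eigenvalue equation for $\hat\xi_p$ with $v_\Lambda\otimes\zeta_p$. This shows that $\partial\hat\sigma_p+\epsilon^{-1}\Lambda(\partial\chi)$ is analytic at $s=0$, with value $\ell^0_p(\partial)$ plus that scalar. So, with $\tau=\hat\sigma_p-\hat\sigma_{p'}$, the function $f=\partial\tau$ is analytic at $s=0$ and vanishes there.

The form $\hat\omega=\langle\hat\xi_{p'},d\hat\xi_p\rangle$ is also analytic at $s=0$. Suppose $\hat\omega(\partial)\ne0$ at a point with $s=0$. Near that point, (3) gives

$$d\tau=f\,\hat\omega/\hat\omega(\partial).$$

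In particular $\partial_s\tau=kf$ with $k$ analytic, and so $\partial_sf=\partial(kf)$. Since $f|_{s=0}=0$, comparing lowest powers of $s$ gives $f\equiv0$. Then $d\tau=0$ on an open set, and hence everywhere. This contradicts Lemma 2.

**Step 3: projection.** Fix $y$. The vectors $\pi\zeta_p$ span $V$, and each is zero or a joint eigenvector of $\mathcal A(x)$. By (G2), given $b$, there are $p$ and an open set of $x$ on which $\pi\zeta_p=g(x)\xi_b$ with $g\ne0$. There $\ell^0_p=\ell_b$.

If $a\ne b$ and $\ell_a\equiv\ell_b$, then $\xi_a$ is a combination of the $\zeta_{p'}$ with $\ell^0_{p'}\equiv\ell^0_p$. Step 2 gives

$$0=\langle\xi_a,\partial\zeta_p\rangle=\langle\xi_a,\partial(g\xi_b)\rangle=g\,\omega_{ab}(\partial).$$

By analyticity, $\omega_{ab}\equiv0$. ∎

## 3. Proof of Theorem C

Call a pair $(a,b)$ *separated* if $\ell_a\not\equiv\ell_b$. Choose $x_0$ at which $\ell_a\ne\ell_b$ for all separated pairs. Put

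$$\psi_b(x)=e^{\kappa\sigma_b(x)}U(x_0,x)\xi_b(x).$$

By unitarity, it suffices to show that $\psi_b(y)-\psi_b(x_0)=O(h^{-\delta})$ uniformly in $y$. Differentiation gives

$$d\psi_b=\sum_a e^{\kappa(\sigma_b-\sigma_a)}\omega_{ab}\,\psi_a,\qquad\|d\psi_b\|=\|d\xi_b\|.\tag{5}$$

By Proposition 1, only separated pairs occur in the sum. Let $\Xi$ be the matrix with columns $\xi_b$. In this section, implied constants depend only on the modules and on the fixed choices made.

**Good segments.** Let $X'$ be the set of $y\in X_N$ with $(\ell_b-\ell_a)_{x_0}(y-x_0)\neq0$ for all separated pairs. It is dense and semialgebraic. For $y\in X'$, restrict everything to the segment $x_0+t(y-x_0)$, $0\le t\le1$. For separated pairs, $p_{ab}=\dot\sigma_b-\dot\sigma_a$ is analytic and nonzero at $t=0$, so it has finitely many zeros. For $\gamma>0$ put

$$Z(y,\gamma)=\{t\in[0,1]:\ |p_{ab}(t)|\le\gamma\|\dot\Xi(t)\|\text{ for some separated pair}\}.$$

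Call $y$ *$(\rho,\gamma)$-good* if $\|\Xi(t)-\Xi(t')\|\le\rho$ whenever $[t,t']\subset Z(y,\gamma)$. This is a semialgebraic condition on $(y,\rho,\gamma)$. As $\gamma\downarrow0$, the compact sets $Z(y,\gamma)$ decrease to a finite set. So, for fixed $y$ and $\rho>0$, the condition holds for all small $\gamma$.

We claim that if $y$ is $(\rho,\gamma)$-good, then

$$\psi_b(y)-\psi_b(x_0)=O\big(\rho+(\gamma h)^{-1}\big).$$

By uniform finiteness in semialgebraic families, $[0,1]$ can be cut into a number of intervals, bounded independently of $y$ and $\gamma$, such that:

* the interior of each interval lies inside or outside $Z(y,\gamma)$;
* all entries of $\Xi$ are monotone on each interval;
* on each outside interval, all the functions $r_{ab}=\omega_{ab}(\partial_t)/p_{ab}$ are monotone.

In particular $\Xi$ has total variation $O(1)$. By (5), so does each $\psi_a$. On an inside interval, $\Xi$ and hence $\psi_b$ have variation $O(\rho)$. On an outside interval $I$, the function $r_{ab}$ has supremum and variation $O(1/\gamma)$, and integration by parts gives

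$$\int_I e^{\kappa(\sigma_b-\sigma_a)}\omega_{ab}\,\psi_a=\frac1\kappa\int_I r_{ab}\,\psi_a\;d\,e^{\kappa(\sigma_b-\sigma_a)}=O\big((\gamma h)^{-1}\big).$$

This proves the claim.

**Uniformity.** The Yomdin–Gromov lemma [BN] states that a bounded semialgebraic set is a finite union of images of semialgebraic $C^1$ maps from open unit cubes, with bounded derivatives. Apply it to

$$\big\{\big(y/\sqrt{1+|y|^2},\ \Xi(y)\big):y\in X'\big\}.$$

We get finitely many semialgebraic $C^1$ maps $\phi_j:(0,1)^{k_j}\to X'$ whose images cover $X'$, such that each $\Xi\circ\phi_j$ has bounded derivative. By (5), the maps $\psi_b\circ\phi_j$ are Lipschitz with a constant independent of $h$.

Consider the following statement about $(\rho,\gamma)\in(0,1]^2$:

> For every $j$, each point of the $j$-th cube is within $\rho$ of a point whose image under $\phi_j$ is $(\rho,\gamma)$-good.

It is semialgebraic, and it remains true when $\gamma$ decreases. For each $\rho$ it holds for some $\gamma$, because each cube has a finite $\rho$-net. The supremum of such $\gamma$ is thus a positive semialgebraic function of $\rho$. So there is an integer $m\ge1$ such that the statement holds with $\gamma=\rho^m$ for all small $\rho$.

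Consequently $\psi_b(y)-\psi_b(x_0)=O(\rho+\rho^{-m}h^{-1})$ on $X'$, and by continuity on $X_N$. For large $h$, take $\rho=h^{-1/(m+1)}$. For bounded $h$ the theorem is trivial. ∎

## 4. Connection matrices

*Proof of Theorem A.* Fix $\chi$, and take $N=2$, $z_1=0$, $z_2=z$. Parallel transport $U(R,r)$ in $z$ solves (1). Hence

$$C(\chi)=\lim_{r\to0,\ R\to\infty}R^{-\kappa\Omega_0}e^{-\kappa R\chi^{(2)}}\,U(R,r)\,r^{\kappa\Omega},$$

and all factors are unitary.

Let $\xi(z)$ be the Bethe vector with $\xi(0)=\xi_{a\otimes b}$ and $\xi(\infty)=\xi_a\otimes\xi_b$. Let $E(z)$ be its eigenvalue for $\chi^{(2)}+\Omega/z$. By Rellich's theorem [K2], $zE$ is analytic at $0$ and $E$ is analytic at $\infty$.

At $0$ we get $E=c/z+O(1)$, where $\Omega\xi(0)=c\,\xi(0)$. Pairing the eigenvalue equation with $\xi(\infty)$ gives, at infinity,

$$E=(\operatorname{wt}b,\chi)+(\operatorname{wt}a,\operatorname{wt}b)/z+O(z^{-2}).$$

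So the limit

$$\theta_{ab}(\chi)=\lim_{r\to0,\ R\to\infty}\Big(\int_r^RE\,dz+c\log r-(\operatorname{wt}b,\chi)R-(\operatorname{wt}a,\operatorname{wt}b)\log R\Big)\tag{6}$$

exists. By Theorem C, $U(R,r)\xi(r)=e^{\kappa\int_r^RE\,dz}\xi(R)+O(h^{-\delta})$, uniformly in $r,R,\chi$. Now let $r\to0$ and $R\to\infty$ with $h$ and $\chi$ fixed. ∎

In type A, identify $B(\lambda)$ with semistandard tableaux. Write $T_1\cdot T_2$ for the result of row-inserting $T_2$ into $T_1$. Use the same Bethe vectors for $\chi$ and $-\chi$.

**Corollary 3.** *Let $\chi=-2\pi u$. Up to a phase and an error $O(h^{-\delta})$ uniform in $u$, the operator $C^{-1}$ sends $\xi_{T_1}\otimes\xi_{T_2}$ to the Bethe vector of an irreducible summand of $V\otimes W$ labelled by*

* *$T_2\cdot T_1$, if $u_1<\dots<u_n$;*
* *$T_1\cdot T_2$, if $u_1>\dots>u_n$.*

*Proof.* In Kashiwara's convention, $T_1\otimes T_2\mapsto T_2\cdot T_1$ is the unique isomorphism of each component with a tableau crystal. So Theorem A gives the first case. Multiplying solutions by $e^{\kappa z\Delta(\chi)}$ turns equation (1) for $-\chi$ into equation (1) for $\chi$ with the factors exchanged. This respects the normalizations at $0$ and $\infty$, and gives the second case. ∎

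For $W=\mathbb C^n$, the limit of $C$ is therefore Schensted column deletion in the first chamber and row deletion in the second. (In [X1] row deletion is attached to the first chamber. With the signs of (1), the rank-one computation in §1.2 forces the assignment given here.) Iterating the second case with symmetric powers $W$ gives the inverse RSK correspondence. The recording tableau is the chain of summands.

As $u\to u_{\rm cat}$, the Bethe basis tends to the Gelfand–Tsetlin basis with the same labels [BGW, §5]. Since the estimate is uniform, it persists in this regime, however the limits $h\to\infty$ and $u\to u_{\rm cat}$ are combined.

## 5. Stokes matrices

For Hermitian matrices $D,\Theta$, let $\Theta_D$ be the part of $\Theta$ that is block diagonal for $D$. The system $F'=\kappa(D+\Theta/z)F$ is non-resonant. It has matrices $C,S$ defined as in §1.1, with $\Theta_D$ in place of $\Omega_0$.

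By the classical theory ([B]; compare [X1, §3.1]), $Ce^{-h\Theta}C^{-1}=e^{-h\Theta_D}S_-S$. Here $S-1$ strictly raises the eigenvalues of $D$, and $S_--1$ strictly lowers them, $S_-$ being the other Stokes matrix. The left side is Hermitian because $C$ is unitary. Uniqueness of the block Gauss decomposition then gives $S_-=e^{h\Theta_D}S^*e^{-h\Theta_D}$ and

$$Ce^{-h\Theta}C^{-1}=S^*e^{-h\Theta_D}S.\tag{7}$$

Thus the left side determines $S$, continuously.

In the next two lemmas $h$ is fixed. They are forms of the isomonodromy and factorization properties in [TL, X2]. We include proofs for numerical $h$ and general $\mathfrak g$. Let $T^V(\chi',\chi)$ be the parallel transport of $d-\kappa\Gamma$ on $V$. It is unitary and preserves weights.

**Lemma 4.** *With $T=T^V(\chi',\chi)\otimes T^W(\chi',\chi)$, we have $S(\chi')=TS(\chi)T^{-1}$.*

*Proof.* Apply flatness to the rectangle $[r,R]\times[\chi,\chi']$. In the $\chi$-direction, $A=z\,d\chi^{(2)}+\Delta(\Gamma)$. As $z=r\to0$, the transport tends to $T^{V\otimes W}$, which commutes with $\Omega$.

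At $z=R$, the gauge transformation $e^{-\kappa R\chi^{(2)}}$ turns the form into

$$\Gamma^{(1)}+\Gamma^{(2)}+\sum_{\alpha}e^{\kappa R\alpha(\chi)}\,e_\alpha\otimes e_{-\alpha}\,\frac{d\alpha(\chi)}{\alpha(\chi)}.$$

By Duhamel's formula and one integration by parts, the oscillating terms change the transport by $O(1/R)$. So the transport tends to $T$, which commutes with $\Omega_0$. The limit formula for $C$ in §4 now gives $C(\chi')T^{V\otimes W}=TC(\chi)$. Hence the left side of (7) is conjugated by $T$.

For $\chi'$ near $\chi$, strict inequalities between the values of weights of $W$ at $\chi$ persist at $\chi'$. So $TS(\chi)T^{-1}-1$ strictly raises the eigenvalues of $\chi'^{(2)}$. Uniqueness in (7) proves the lemma locally, and hence on $\mathfrak h_+$. ∎

Let $\chi_0$ be the orthogonal projection of $\chi$ to $\ker\alpha_i$, and put $\chi_t=\chi_0+t(\chi-\chi_0)$. For $j\neq i$ we have $\alpha_j(\chi_0)\geq\alpha_j(\chi)>0$, so $\chi_0$ is an interior point of the wall. The part of $\Omega$ that is block diagonal for $\chi_0^{(2)}$ is

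$$\Omega'=\Omega_0+e_{\alpha_i}\otimes e_{-\alpha_i}+e_{-\alpha_i}\otimes e_{\alpha_i}.$$

For $0\le t\le1$, let $C_t,S_t$ belong to the system $(\chi_t^{(2)},\Omega)$, and $C'_t,S'_t$ to the system $(\chi_t^{(2)},\Omega')$. The latter two commute with $\chi_0^{(2)}$, and $C'_0=1$.

**Lemma 5.** *As $t\downarrow0$, the part of $S(\chi_t)$ that is block diagonal for $\chi_0^{(2)}$ equals $S'_t+o(1)$.*

*Proof.* Let $F(z,t)$ and $\Phi(z,t)$ be the solutions of the two systems normalized at $z=0$. For $z>0$ they are unitary and continuous in $t\in[0,1]$. Put

$$Q_t=\sum_{\alpha\ne\pm\alpha_i}\frac{e_\alpha\otimes e_{-\alpha}}{\alpha(\chi_t)}.$$

Then $Q_t$ is bounded and $[Q_t,\chi_t^{(2)}]=\Omega-\Omega'$. Therefore

$$\partial_z\big(\Phi^{-1}(1-Q_t/z)F\big)=O(z^{-2})$$

uniformly in $t$. So $\Phi^{-1}F$ converges to $(C'_t)^{-1}C_t$ as $z\to\infty$, uniformly in $t\in[0,1]$. It follows that $C_t=C'_tC_0+o(1)$.

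Put $N_t=C'_tS_0(C'_t)^{-1}$. Then $N_t-1$ strictly raises the eigenvalues of $\chi_0^{(2)}$. Applying (7) twice,

$$C_te^{-h\Omega}C_t^{-1}=(S'_tN_t)^*e^{-h\Omega_0}(S'_tN_t)+o(1).$$

For small $t>0$, the ordering of weights by $\chi_t$ is independent of $t$ and refines the ordering by $\chi_0$. The Gauss decomposition is uniformly continuous on the compact set of unitary conjugates of $e^{-h\Omega}$. So $S(\chi_t)=S'_tN_t+o(1)$. Taking block diagonal parts finishes the proof. ∎

*Proof of Theorem B.* **The rank-one calculation.** Let $\bar\xi_b=\lim_{t\to0}\xi_b(\chi_t)$. Put $\varphi=\varphi_i(b)$, $\varepsilon=\varepsilon_i(b)$ and $d=(\alpha_i,\alpha_i)/2$. By (G3), $\bar\xi_b$ lies in an irreducible module for the $\mathfrak{sl}_2$ of $\alpha_i$. It is $\varepsilon$ steps from the top and $\varphi$ steps from the bottom.

If $\varphi=0$, then $\bar\xi_b\otimes w_-$ spans an invariant line of the system $(\chi_t^{(2)},\Omega')$, and $S'_t$ fixes it.

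If $\varphi>0$, then $\bar\xi_{\tilde f_ib}\otimes w_+$ and $\bar\xi_b\otimes w_-$ span an invariant plane. On this plane

$$\Omega'=(\operatorname{wt}b,\nu)-d\begin{pmatrix}1&k\\k&\varphi-\varepsilon\end{pmatrix},\qquad k^2=\varphi(\varepsilon+1),\qquad S'_t=\begin{pmatrix}1&s_b(t)\\0&1\end{pmatrix}.$$

The first matrix has eigenvalues $\varphi+1$ and $-\varepsilon$. Put $Q=e^{hd}=q_i^2$. Taking traces in (7) gives

$$Q^{\varphi+1}+Q^{-\varepsilon}=Q\,(1+|s_b(t)|^2)+Q^{\varphi-\varepsilon}.$$

Thus $|s_b(t)|^2=(Q^\varphi-1)(1-Q^{-\varepsilon-1})$. Set $s_b(t)=0$ when $\varphi=0$. In both cases, the $(w_+,w_-)$ entry of $S'_t$ sends $\bar\xi_b$ to $s_b(t)\bar\xi_{\tilde f_ib}$.

**Transport back to $\chi$.** The vectors $w_\pm$ have the same $\chi_0$-eigenvalue. So Lemma 5 gives

$$S_i(\chi_t)\bar\xi_b=s_b(t)\bar\xi_{\tilde f_ib}+o(1).$$

Extremal weight spaces are one-dimensional, so $T^W$ multiplies $w_\pm$ by phases. By Lemma 4,

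$$S_i(\chi)=c_t\,T_t^{-1}S_i(\chi_t)T_t,\qquad T_t=T^V(\chi_t,\chi),\quad|c_t|=1.$$

By compactness there is a sequence $t\to0$ along which $T_t\to T_*$ and $c_ts_b(t)\to s_b$ for all $b$. The orthonormal weight vectors $\eta_b=T_*^{-1}\bar\xi_b$ then satisfy $S_i(\chi)\eta_b=s_b\eta_{\tilde f_ib}$.

Apply Theorem C with $N=1$ and $z_1=0$. Uniformly in $t$ and $\chi$, the vector $T_t^{-1}\xi_b(\chi_t)$ is within $O(h^{-\delta})$ of a unimodular multiple of $\xi_b(\chi)$. So the same holds for $\eta_b$. Multiplying the $\eta_b$ by phases completes the proof. ∎

## 6. The correction in Theorem B is necessary

Take $\mathfrak{sl}_3$, $\lambda=(3,1,0)$, $W=\mathbb C^3$, $i=1$ and $q=e^{h/2}$. The weight $(2,1,1)$ has two crystal elements $a,b$, with $\varphi_1(a)=2$ and $\varphi_1(b)=1$.

**Proposition 6.** *For all $\chi$ outside a meagre subset of $\mathfrak h_+$:*

1. *$q^{-2}\|S_i(\chi)\xi_b(\chi)\|$ tends to $0$ as $h\to\infty$, but is not $O(e^{-ch})$ for any $c>0$;*
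2. *no rescaling of $S_i(\chi)\xi_b(\chi)$ converges to $\xi_{\tilde f_1b}(\chi)$.*

By part 1, the nonzero matrix coefficients of $S_i$ in the Bethe basis cannot all have the form $e^{hc}(1+O(h^{-1}))$. So the hypothesis quoted in §1.1 fails in this example.

*Proof.* Let $P=P_h(\chi)$ be the orthogonal projection onto $\eta_a$. It is the spectral projection for the larger eigenvalue of $S_i^*S_i$ on this weight space. By Lemma 4, $dP=\kappa[\Gamma,P]$.

By Theorem B, $P$ tends uniformly to the projection onto $\xi_a$. Also $|s_a|\sim q^2$ and $|s_b|\sim q$. This gives the convergence to $0$ in part 1. It also shows that if either remaining assertion fails at $\chi$, then $\|P\xi_b\|$ is exponentially small. In that case $\chi$ lies in one of the closed sets

$$Z_m=\{\chi:\ \|P_h\xi_b\|\le e^{-h/m}\text{ for all }h\ge m\},\qquad m=1,2,\dots$$

It remains to show that these have empty interior. Suppose $Z_m$ contains a ball. Integrate

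$$d(P\xi_b)=\kappa(\Gamma-\ell_b)P\xi_b+P\,d\xi_b$$

along a segment in that ball and let $h\to\infty$. Since $d\xi_b$ is a multiple of $\xi_a$, we get $\int d\xi_b=0$. So $\xi_b$ is constant on the ball. By analyticity, $\xi_b$ and $\xi_a$ are constant on $\mathfrak h_+$.

Let $v$ be the unit highest vector and $f_j=e_{-\alpha_j}$. By (G3) at the two walls, each of $f_1f_2v$ and $f_2f_1v$ is then proportional to $\xi_a$ or $\xi_b$. But their Gram matrix is $\begin{pmatrix}3&2\\2&4\end{pmatrix}$, so they are neither parallel nor orthogonal. This is a contradiction. ∎
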